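# Posterior sampling in total variation for the random linear model, up to the AMP threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Bayesian linear regression with a Gaussian design, a bounded i.i.d. prior, and proportionally many measurements and unknowns. Below the AMP threshold, Cui, Yu and Liu sample a smoothed posterior with KL error $\varepsilon N$. We sample the posterior itself, with expected total variation error $\varepsilon$, in time polynomial in $N$ and $1/\varepsilon$. We also approximate the marginal likelihood within a factor $1\pm\varepsilon$. The results hold at every noise level below the AMP threshold, apart from critical points that can occur for only countably many aspect ratios.

## 1. Introduction

### 1.1 The model

Fix $\alpha,\Delta>0$ and a probability measure $\pi$ on $[-L,L]$ that is not a point mass. Let $M=\lceil\alpha N\rceil$ and
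$$y=X\theta/\sqrt N+\sqrt\Delta\,w,\qquad \theta\sim\pi^{\otimes N},$$
where $X\in\mathbb R^{M\times N}$ and $w\in\mathbb R^M$ have independent standard Gaussian entries, independent of $\theta$. This is the model of [CYL], multiplied by $\sqrt\alpha$. Let $\mu$ be the law of $\theta$ given $(X,y)$.

Consider the scalar channel $\gamma\theta_1+\sqrt\gamma\,G$ with $G\sim N(0,1)$. Let $\mathsf i(\gamma)$ be its mutual information. Let $\mathsf e(\gamma)$ and $\mathsf q(\gamma)$ be the first and second moments of the posterior variance. Then $\mathsf i'=\mathsf e/2$, $\mathsf e'=-\mathsf q$, $\mathsf q$ is continuous, and $0<\mathsf e(\gamma)\le1/\gamma$ [GSV, GWSV].

As in [CYL], $\Delta_{\rm AMP}$ is the supremum of those $\Delta$ for which
$$E=\mathsf e\big(\alpha/(\Delta'+E)\big)$$
has a unique solution $E\ge0$ for every $\Delta'\in[0,\Delta]$. Here $\mathsf e(\infty)=0$.

### 1.2 Previous results

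For $\Delta<\Delta_{\rm AMP}$ and fixed $\varepsilon>0$, Cui, Yu and Liu [CYL] sample a Gaussian smoothing of $\mu$ with KL error at most $\varepsilon N$. Their Wasserstein guarantee is on the scale $\sqrt N$ and assumes an unproved bound on posterior covariances. Neither result controls total variation.

Montanari and Wu obtain normalized Wasserstein guarantees in restricted ranges of the signal-to-noise ratio [MW1]. They also give a polynomial-time sampler when a log-concave decomposition is available, which they establish for $M/N$ above a constant [MW2].

For sparse priors, total variation samplers are given in [KSTZ1, KSTZ2, LXC]. These need $M$ to exceed the sparsity by at least logarithmic factors, so they do not cover a fixed prior with $M\asymp N$.

Total variation sampling up to the threshold has recently been achieved for two models with $\pm1$ spins and Wigner disorder. For the Sherrington–Kirkpatrick model at $\beta<1$, see [LSS, HLY, DHMR, OAI]. For $\mathbb Z_2$ synchronization, Li [Li] obtains error $o(1)$, without polynomial dependence on $1/\varepsilon$. I know of no corresponding result for the linear model, even with a constant total variation error.

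### 1.3 New results

Our hypothesis is strict stability of the state evolution fixed points.

**(S)** For every $t\ge0$, every solution of $\gamma=t+\alpha/(\Delta+\mathsf e(\gamma))$ satisfies $\alpha\,\mathsf q(\gamma)<(\Delta+\mathsf e(\gamma))^2$.

We count real arithmetic, elementary functions, and uniform or Gaussian draws as unit operations. We do the same for normalizing, sampling, and computing the mean and variance of the scalar measures
$$\pi_{h,\gamma}(dx)\propto e^{hx-\gamma x^2/2}\pi(dx).$$
For finitely supported $\pi$ these are elementary operations.

**Theorem 1.** Assume (S). There are a constant $C=C(\pi,\alpha,\Delta)$ and a randomized algorithm with the following properties, for all $N\ge2$ and $\varepsilon\in(0,1/2)$. On input $(X,y,\varepsilon)$ it uses at most $(N/\varepsilon)^C$ operations and returns:

1. a sample whose law $\mu^{\rm alg}$ given $(X,y)$ satisfies $\mathbb E\,\|\mu^{\rm alg}-\mu\|_{\rm TV}\le\varepsilon$;
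2. a number that is within a factor $1\pm\varepsilon$ of the marginal likelihood $p(y\mid X)$, with probability at least $1-\varepsilon$ over the data and the algorithm.

**Proposition 2.** For every $\alpha$ outside a countable set depending only on $\pi$, (S) holds for all $\Delta\in(0,\Delta_{\rm AMP})$. For the remaining $\alpha$, it holds for almost every $\Delta\in(0,\Delta_{\rm AMP})$.

Since the prior is bounded, Theorem 1 gives $\mathbb E\,W_2^2(\mu^{\rm alg},\mu)\le4L^2N\varepsilon$, with no covariance assumption. After convolution with $N(0,\sigma^2I)$, the KL divergence is at most $W_2^2/(2\sigma^2)$ by convexity. So both kinds of error in [CYL] can be made smaller than any fixed power of $N$, without normalization, in polynomial time.

When there is a hard phase just above $\Delta_{\rm AMP}$, a sampler in that phase would yield an efficient estimator that beats AMP. This is conjectured to be impossible [BMDK].

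Our algorithm differs from that of [CYL], and its exponent is not optimized. We do not treat the critical points excluded in Proposition 2, at which the inequality in (S) becomes an equality for $t=0$.

### 1.4 Method

We query $X$ along $O(\log N)$ adaptive directions. We show that the answers have the law of exact Gaussian observations of $\theta$, up to a polynomial likelihood ratio (§3–4). A second moment argument shows that the unqueried part of $X$ costs only another polynomial factor (§5–6). This gives a computable polynomial-factor estimate of the partition function. A backtracking walk turns that estimate into an accurate sampler (§7).

Several ingredients come from earlier work:

- Gaussian conditioning along AMP is due to Bolthausen [B1] and Bayati–Montanari [BM]. See [LW] for a growing number of iterations.
- Second moments conditional on AMP iterates appear in [B2, DS].
- Section 5 uses the one-measurement entropy bound of [RP] and an area argument as in [BMDK].
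- The observation path is stochastic localization, as in [EMS].
- The walk is a variant of that of Sinclair and Jerrum [SJ], which is analyzed under average-case errors in [R+].

The main new step is Proposition 7. Standard concentration inequalities are used as in [V].

## 2. Fixed points and side information

**Proof of Proposition 2.** Put $D(\gamma)=\alpha/\gamma-\mathsf e(\gamma)$. Positive solutions $E$ at noise level $\Delta'$ correspond to solutions of $D(\gamma)=\Delta'$.

Let $\Delta<\Delta_1<\Delta_{\rm AMP}$. At $\Delta'=0$, $E=0$ is already a solution, so $D$ has no zero. Also $D(0+)=\infty$, $D(\infty)=0$, and $D$ takes each value in $(0,\Delta_1]$ exactly once. Hence $\{D<\Delta_1\}$ is an interval $(\gamma_1,\infty)$ on which $D$ decreases. On this interval $\gamma^2\mathsf q(\gamma)\le\alpha$.

A solution $\gamma$ in (S) has $D(\gamma)\le\Delta$, so $\gamma>\gamma_1$. Therefore
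$$\frac{\alpha\mathsf q(\gamma)}{(\Delta+\mathsf e(\gamma))^2}=\frac{(\gamma-t)^2\mathsf q(\gamma)}{\alpha}\le1 .$$
Equality requires $t=0$ and $\gamma^2\mathsf q(\gamma)=\alpha$. Then $\alpha$ is a local maximum value of $\gamma^2\mathsf q(\gamma)$. There are countably many such values, since each is the maximum over some rational interval. Equality also makes $\Delta$ a critical value of the $C^1$ function $D$, and these form a null set. ∎

From now on assume (S). For $t\ge0$ and $\rho\in[0,1]$ with $\rho N$ an integer, define the side information
$$S=\big(h_0,(\theta_i)_{i>\rho N}\big),\qquad h_0=t\theta+\sqrt t\,g^\circ,$$
where $g^\circ\sim N(0,I_N)$ is independent of everything else.

Let $\nu[h,\gamma]$ be the product measure with factors $\pi_{h_i,\gamma}$ for $i\le\rho N$ and point masses at $\theta_i$ for $i>\rho N$. Let $m[h,\gamma]$ and $d[h,\gamma]$ be its vectors of means and variances. Their $i$-th coordinates are cumulants of a bounded variable, and so are uniformly Lipschitz in $(h_i,\gamma)$. Moreover $\partial m_i/\partial h_i=d_i\in[0,L^2]$.

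The law of $\theta$ given $S$ is $\nu_0=\nu[h_0,t]$. Write $\varphi_\omega$ for the $N(0,\omega I_M)$ density, and put
$$\ell(\vartheta)=\varphi_\Delta(y-X\vartheta/\sqrt N),\qquad Z=\int\ell\,d\nu_0=p(y\mid X,S).$$

Fix an integer $T>\alpha L^2/\Delta^2$. Call $(t,\rho)$ *admissible* if $\rho=1$ or $t\ge T$, and consider only admissible pairs. Let
$$F(\gamma)=t+\frac{\alpha}{\Delta+\rho\,\mathsf e(\gamma)} .$$
Every fixed point of $F$ has $F'<1$. For $\rho=1$ this is (S), and for $t\ge T$ it follows from $\mathsf q(\gamma)\le L^2/\gamma$. So $F$ has a unique fixed point $\bar\gamma$. Put
$$\bar E=\rho\,\mathsf e(\bar\gamma),\qquad\bar\tau=\Delta+\bar E,\qquad\bar q=\rho\,\mathsf q(\bar\gamma).$$

Restrict to $t\le t_{\max}$. The map $F$ is nondecreasing, with values in $[t,t+\alpha/\Delta]$. Its iterates from the two endpoints converge monotonically to $\bar\gamma$. By Dini's theorem, its iterates converge uniformly in $(t,\rho)$ and in the starting point. In particular $\bar\gamma$ is continuous, and by compactness
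$$\kappa:=\sup_{t,\rho}\sqrt{\alpha\bar q}\,/\,\bar\tau<1 .$$
Set $\kappa_1=(1+\kappa)/2$ and $k=\lceil\log N/\log(1/\kappa_1)\rceil$.

Constants $C,c$ depend only on $(\pi,\alpha,\Delta,t_{\max})$. In §3–6, $N$ is sufficiently large and all bounds are uniform in $(t,\rho)$.

## 3. The partition function estimator

Draw a *seed* $g_0,\dots,g_{k-1}$ of independent $N(0,I_N)$ vectors. Let $\mathbb P$ be the joint law of the model and the seed.

The procedure builds orthonormal vectors $v_1,v_2,\ldots\in\mathbb R^N$ and $e_0,e_1,\ldots\in\mathbb R^M$. Let $\Pi_j$ project onto $\mathrm{span}(v_1,\dots,v_j)$, with $\Pi_0=0$ and $\Pi_j^\perp=I-\Pi_j$. Let $R_j$ project onto $\{e_0,\dots,e_{j-1}\}^\perp$.

Start from $h_0$ and $\gamma_0=t$. Write $\nu_j,m_j,d_j$ for $\nu,m,d$ evaluated at $[h_j,\gamma_j]$. Round $j=0,\dots,k-1$ has two steps.

**Column step.** If $j=0$, set $x_0=y$, $\beta_0=1$ and $\tau_0=\omega_0=\Delta+\int x^2\pi(dx)$.

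If $j\ge1$, let $v_j$ be the unit vector along $\Pi_{j-1}^\perp m_j$. If that vector is zero, choose $v_j\perp v_1,\dots,v_{j-1}$ by a fixed rule. In both cases $\Pi_jm_j=m_j$. Set
$$\beta_j=\frac{\langle v_j,m_j\rangle}{\sqrt N},\qquad\tau_j=\Delta+\frac1N\sum_id_{j,i},\qquad\omega_j=\frac{\tau_j}{\tau_j+\beta_j^2},\qquad x_j=-R_jXv_j .$$

**Row step.** Set $e_j=x_j/\|x_j\|$, $a_j=\|x_j\|/\sqrt N$ and $b_j=a_j\beta_j/\tau_j\ge0$. Then set
$$z_j=\Pi_j^\perp X^\top e_j+\Pi_j(b_jm_j+g_j),\qquad h_{j+1}=h_j+b_jz_j,\qquad\gamma_{j+1}=\gamma_j+b_j^2 .$$

The output is
$$\begin{aligned}\hat Z={}&\varphi_{\omega_0}(y)\prod_{j=1}^{k-1}\omega_j^{-(M-j)/2}\exp\Big\{\tfrac12(1-\omega_j^{-1})\|x_j\|^2-b_j\langle z_j,m_j\rangle+\tfrac12b_j^2\|m_j\|^2\Big\}\\&\times\int e^{\langle h_k-h_0,\vartheta\rangle-(\gamma_k-t)\|\vartheta\|^2/2}\,\nu_0(d\vartheta).\end{aligned}\tag{1}$$
The integral factorizes, so computing $\hat Z$ takes $O(N^2\log N)$ operations.

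**Theorem 3.** Take $t_{\max}=T$. Then $\mathbb E[\hat Z/Z]=1$, and
$$\mathbb P\big(Z>e^{Cs}\hat Z\big)\le e^{-s}\qquad\text{for }\log N\le s\le cN .$$

The proof occupies the rest of this section and §4–6.

Let $\mathcal F_j=\sigma(S,(x_i,z_i)_{i<j})$. The quantities $m_j,v_j,\beta_j,\tau_j,\omega_j,R_j$ are $\mathcal F_j$-measurable, and we define them for $j=k$ too. The procedure's scalars are predictions of the following quantities, which depend on $\theta$:
$$\beta_j^*=\frac{\langle v_j,\theta\rangle}{\sqrt N},\qquad\tau_j^*=\Delta+\frac{\|\Pi_j^\perp\theta\|^2}N,\qquad\omega_j^*=\frac{\tau_j^*}{\tau_j^*+\beta_j^{*2}},\qquad b_j^*=\frac{a_j\beta_j^*}{\tau_j^*}.$$
For $j=0$ we instead take $\beta_0^*=1$ and $\omega_0^*=\tau_0^*$. For $j\ge1$ we have $\tau_{j-1}^*=\tau_j^*+\beta_j^{*2}$. All the $\beta$'s are bounded, and all the $\tau$'s and $\omega$'s lie in $[c,C]$. Put
$$u_j=\theta-m_j,\qquad\psi_j=\frac{\Pi_j^\perp\theta}{\sqrt{N\tau_j^*}},\qquad\Xi_j=(b_j^*-b_j)\Pi_j^\perp\theta-b_j\Pi_ju_j .$$

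**Lemma 4.** Under $\mathbb P$, for $0\le j<k$:

(a) given $(\theta,\mathcal F_j)$, $x_j\sim N(0,\omega_j^*R_j)$;

(b) given $(\theta,\mathcal F_j,x_j)$, $z_j\sim N(b_j\theta+\Xi_j,\ I-\psi_j\psi_j^\top)$;

(c) given $(\theta,\mathcal F_{j+1})$, the matrix $R_{j+1}X\Pi_j^\perp$ has i.i.d. rows $N(0,\Pi_j^\perp-\psi_j\psi_j^\top)$, when written in an orthonormal basis of the range of $R_{j+1}$.

*Proof.* We show by induction that, given $(\theta,\mathcal F_j)$, (a) holds and
$$R_jX\Pi_j^\perp=\frac{\beta_j^*}{\sqrt N\,\tau_j^*}\,x_j(\Pi_j^\perp\theta)^\top+X'.\tag{2}$$
Here $X'$ is independent of $x_j$ and has i.i.d. rows $N(0,\Pi_j^\perp-\psi_j\psi_j^\top)$ on the range of $R_j$. Splitting (2) along $e_j$ and its orthogonal complement then gives (b) and (c).

For $j=0$, (2) is the Gaussian regression of each row of $X$ on the corresponding entry of $y$.

For $j\ge1$, let $\xi$ be a row as in (c) for $j-1$. Then $-\langle\xi,v_j\rangle$ has variance $1-\beta_j^{*2}/\tau_{j-1}^*=\omega_j^*$. Its covariance with $\Pi_j^\perp\xi$ is $\beta_j^*\Pi_j^\perp\theta/(\sqrt N\tau_{j-1}^*)$. This gives (a) and the regression coefficient in (2). The residual covariance is as stated because
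$$\frac1{\tau_{j-1}^*}+\frac{\beta_j^{*2}}{\tau_{j-1}^*\tau_j^*}=\frac1{\tau_j^*}.\qquad∎$$

## 4. Comparison with exact Gaussian channels

### 4.1 Ideal laws and a transfer lemma

For deterministic $\delta=(\delta_0,\dots,\delta_{k-1})$, define a law $\mathbb P^\delta$ of $(\theta,S,(x_j,z_j)_{j<k})$ as follows. The pair $(\theta,S)$ has its true law. Then, successively,
$$x_j\sim N(0,\omega_jR_j),\qquad z_j\sim N(b_j\theta+\delta_ju_j,\ I).$$
All other quantities are computed from the transcript by the formulas of §3, which do not involve $\delta$.

By Bayes' rule, under $\mathbb P^\delta$ the law of $\theta$ given $\mathcal F_j$, or given $(\mathcal F_j,x_j)$, is the product measure $\nu[h_j^\delta,\gamma_j^\delta]$, where
$$h_j^\delta=h_0+\sum_{i<j}(b_i+\delta_i)(z_i+\delta_im_i),\qquad\gamma_j^\delta=t+\sum_{i<j}(b_i+\delta_i)^2 .$$
Call its mean $m_j^\delta$. For $\delta=0$ this measure is $\nu_j$.

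Let $\Lambda_j^\delta=\log(d\mathbb P/d\mathbb P^\delta)$ on $\sigma(\theta,\mathcal F_j)$. Define the accumulated mismatch
$$H_j^\delta=\sum_{i<j}\Big[N(\omega_i^*-\omega_i)^2+\|\Xi_i-\delta_iu_i\|^2\Big].$$
Write $\Lambda_j$ and $H_j$ when $\delta=0$.

Call $Y\ge0$ *tame* under a law if $\mathbb E\,e^{Y/C}\le e^{Ck}$ under that law. A sum of boundedly many tame variables is tame. So is the square of a variable with subgaussian norm at most $C$. So is $\|\Pi u\|^2$, if $\Pi$ is a fixed projection of rank at most $k$ and $u$ has independent centered coordinates with subgaussian norms at most $C$.

**Lemma 5 (transfer).** For $x>0$,
$$\mathbb P\big(\Lambda_j^\delta>C(x+k+H_j^\delta)\big)\le e^{-x}.$$
If $Y$ is $\sigma(\theta,\mathcal F_j)$-measurable and tame under $\mathbb P^\delta$, then
$$\mathbb P\big(Y>C(x+k+H_j^\delta)\big)\le2e^{-x}.$$

*Proof.* Fix a small constant $\sigma\in(0,1]$. Using Lemma 4, we bound the conditional $\sigma$-th moment under $\mathbb P$ of each one-step likelihood ratio.

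In a column step, put $\lambda=\omega_i^*/\omega_i\in[c,C]$. The moment is
$$\big[\lambda^{\sigma}(1+\sigma(1-\lambda))\big]^{-(M-i)/2}\le e^{CN(\omega_i^*-\omega_i)^2},$$
because the logarithm of the bracket and its first derivative vanish at $\lambda=1$.

In a row step, the true covariance is at most $I$ and has determinant $\Delta/\tau_i^*\ge c$. So the true density is at most $C$ times that of $N(b_i\theta+\Xi_i,I)$. The first moment of the ratio is therefore at most $Ce^{\|\Xi_i-\delta_iu_i\|^2}$. By Jensen's inequality the same bound holds for the $\sigma$-th moment.

Each mismatch term is known before its step, given $\theta$. Hence $\mathbb E\exp\{\sigma\Lambda_j^\delta-C(j+H_j^\delta)\}\le1$, and Markov's inequality gives the first claim.

For the second claim, tameness gives $\mathbb E\exp\{Y/C-Ck-\Lambda_j^\delta\}\le1$. Apply Markov's inequality and the first claim. ∎

Let $\gamma_+=t+\alpha/\Delta+1$ and $Y_0=N(\tau_0^*-\tau_0)^2$. For $1\le j\le k$ let
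$$\begin{aligned}Y_j={}&\|\Pi_ju_j\|^2+N(\tau_j^*-\tau_j)^2+\mathbf 1_{\{0<b_{j-1}\le1\}}\frac{\|\Pi_{j-1}(m_j-m_{j-1})\|^2}{b_{j-1}^2}\\&+\mathbf 1_{\{\gamma_j\le\gamma_+\}}N\Big[\big(\tau_j-\Delta-\rho\mathsf e(\gamma_j)\big)^2+\big(\|d_j\|^2/N-\rho\mathsf q(\gamma_j)\big)^2\Big].\end{aligned}$$

**Lemma 6.** Each $Y_j$ is tame under $\mathbb P^0$.

*Proof.* Hoeffding's inequality handles $Y_0$. Let $j\ge1$.

Given $\mathcal F_j$, the projection $\Pi_j$ is fixed and $u_j$ has independent, centered, bounded coordinates. This handles the first term.

For the second term, write
$$N(\tau_j^*-\tau_j)=\Big(\|u_j\|^2-\sum_id_{j,i}\Big)-\|\Pi_ju_j\|^2 .$$
Use Hoeffding's inequality and $\|\Pi_ju_j\|^4/N\le4L^2\|\Pi_ju_j\|^2$.

For the third term, condition on $(\mathcal F_{j-1},x_{j-1})$. The coordinates of $z_{j-1}$ are then independent, and uniformly subgaussian when $b_{j-1}\le1$. Each coordinate of $m_j$ is an $L^2b_{j-1}$-Lipschitz function of the same coordinate of $z_{j-1}$. The conditional mean of $m_j$ is $m_{j-1}$. So $(m_j-m_{j-1})/b_{j-1}$ has independent centered subgaussian coordinates.

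For the last term, let $B$ be an independent Brownian motion in $\mathbb R^N$. By the strong Markov property, we can realize $\mathbb P^0$ with
$$z_i=b_i\theta+(B_{\gamma_{i+1}-t}-B_{\gamma_i-t})/b_i,$$
using fresh noise when $b_i=0$. Then $d_j=V(\gamma_j)$, where
$$V(\gamma)=d[h_0+(\gamma-t)\theta+B_{\gamma-t},\ \gamma].$$
The processes $V_i$, $i\le\rho N$, are i.i.d., with $\mathbb EV_i(\gamma)=\mathsf e(\gamma)$ and $\mathbb EV_i(\gamma)^2=\mathsf q(\gamma)$.

For $p=1,2$, the process $N^{-1/2}\sum_i(V_i^p-\mathbb EV_i^p)$ is subgaussian at $\gamma=t$. Its increments on $[t,\gamma_+]$ have subgaussian norm at most $C|\gamma-\gamma'|^{1/2}$. By Dudley's tail bound, the supremum of its absolute value has subgaussian norm at most $C$. ∎

### 4.2 The likelihood ratio is polynomial

Write $\theta^\perp=\Pi_{k-1}^\perp\theta$.

**Proposition 7.** For every $\eta>0$ there are $K_\eta,c_\eta>0$ such that, for large $N$ and $\log N\le s\le c_\eta N$, the following hold with $\mathbb P$-probability at least $1-e^{-2s}$:
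$$\Lambda_k\le K_\eta s,\qquad\|\theta^\perp-u_k\|^2\le K_\eta s,\qquad\Big|\frac{\|u_k\|^2}N-\bar E\Big|\le\eta,\qquad\frac{\|d_k\|^2}N\le\bar q+\eta .\tag{3}$$

Lemma 5 alone loses a constant factor per round, which we can afford only for boundedly many rounds. For the later rounds we compare with $\mathbb P^\delta$, where $\delta$ is a grid point close to the actual errors $b_i^*-b_i$. This shows that the errors feed back with gain $\kappa<1$.

*Proof.* We choose, in this order, a small $\zeta>0$, an integer $J\ge2$, a large $K$, and a small $c_\eta$. The constants $C$ do not depend on these choices. In this proof, $o(1)$ denotes a quantity that tends to zero uniformly as $\zeta\to0$.

Choose $J$ so that $J-1$ or more iterations of $F$, from any starting point, land within $\zeta^2/4$ of $\bar\gamma$. Put $r^2=Ks$. We will take $c_\eta$ small enough that $r^2\le\zeta^2N$.

**Step 1: a good event.** For $J\le j\le k$, let $\mathcal D_j$ be the set of $\delta\in N^{-1/2}\mathbb Z^k$ supported on $[J,j)$ with $N\|\delta\|^2\le r^2$. Since $k\le Cs$, for large $K$ we have
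$$|\mathcal D_j|\le e^{\zeta r^2}\Big(\sum_{n\in\mathbb Z}e^{-\zeta n^2}\Big)^k\le e^{2\zeta r^2}.$$

For a deterministic unit vector $\lambda$ supported on $[J,j)$, put $G_\lambda=\sum_i\lambda_i(z_i-b_i\theta)$ and
$$\Phi_\lambda=\sup\big\{\|d\odot G_\lambda\|:\ d\in[0,L^2]^N,\ \|d-d_J\|^2\le\zeta N\big\},$$
where $\odot$ is the coordinatewise product.

Under $\mathbb P^0$, $G_\lambda$ is standard Gaussian and independent of $\mathcal F_J$. The function $\Phi_\lambda$ is $L^2$-Lipschitz in $G_\lambda$. Since $\|(d-d_J)\odot G\|\le\|d-d_J\|_4\|G\|_4$, its conditional mean is at most $\|d_J\|+2L\zeta^{1/4}\sqrt N$. By Gaussian concentration,
$$Y^\lambda=\big(\Phi_\lambda-\|d_J\|-2L\zeta^{1/4}\sqrt N\big)_+^2+\big(\|G_\lambda\|-\sqrt N\big)_+^2$$
is tame under $\mathbb P^0$.

Consider the following inequalities, for all relevant $j$ and all $\delta\in\mathcal D_j$:
$$Y_j\le C(s+H_j),\qquad\Lambda_k\le C(s+H_k),\qquad|a_j^2-\alpha\omega_j^*|\le C\sqrt{s/N},\tag{4}$$
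$$\|\Pi_j(\theta-m_j^\delta)\|^2\le C(\zeta r^2+H_j^\delta),\qquad Y^{\delta/\|\delta\|}\le C(\zeta r^2+H_j).\tag{5}$$
The last one is required only for $\delta\ne0$.

For (4), use Lemmas 5 and 6 with $x=3s$, and chi-square concentration in Lemma 4(a). For (5), use Lemma 5 with $x=3\zeta r^2$. The first variable in (5) is tame under $\mathbb P^\delta$, because the posterior under that law is a product measure with mean $m_j^\delta$.

By a union bound, if $\zeta K\ge3$, all these inequalities hold with probability at least $1-Cke^{-3s}\ge1-e^{-2s}$. The rest of the proof is deterministic on this event. Note that $c\le a_j\le C$, and that $a_j\le\sqrt\alpha+o(1)$ for $j\ge1$.

**Step 2: the first $J$ rounds.** For $j\ge1$ put $\xi_j=\langle v_j,u_j\rangle=\sqrt N(\beta_j^*-\beta_j)$, so that $\xi_j^2\le Y_j$. Both $b$ and $\omega$ are Lipschitz functions of $(\beta,\tau)$. Hence
$$N(b_j^*-b_j)^2\le CY_j,\qquad H_{j+1}\le H_j+CY_j\le C(s+H_j).$$
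It follows that $H_j,Y_j\le C_Js$ for $j\le J+1$. We now fix $K$ so large that also $H_J+k+s\le\zeta r^2$.

Write $\approx$ for equality up to $C_J\sqrt{s/N}$. We have $b_0^2\approx\alpha/\tau_0^*$, and for $1\le j\le J$,
$$b_j^2\approx\frac{\alpha\,\omega_j^*\beta_j^{*2}}{\tau_j^{*2}}=\frac\alpha{\tau_j^*}-\frac\alpha{\tau_{j-1}^*}.$$
Summing gives $\gamma_{j+1}\approx t+\alpha/\tau_j^*$. In particular $\gamma_{j+1}\le\gamma_+$ when $c_\eta$ is small. The bound on $Y_j$ then gives $\gamma_{j+1}\approx F(\gamma_j)$ for $1\le j\le J$.

The map $F$ is Lipschitz. So for small $c_\eta$, both $\gamma_J$ and $\gamma_{J+1}$ lie within $\zeta^2/2$ of $\bar\gamma$. Consequently $b_J\le\zeta$.

**Step 3: the induction hypothesis.** We prove for $j=J,\dots,k$ that
$$b_i\le\zeta\kappa_1^{\,i-J}\quad(J\le i<j),\qquad N\sum_{J\le i<j}(b_i^*-b_i)^2\le r^2.\tag{$A_j$}$$
The statement $(A_J)$ is empty. Assume $(A_j)$. Below, sums without limits run over $J\le i<j$. Then $\sum b_i\le C\zeta$ and $\sum(b_i^2+b_i^{*2})\le C\zeta^2$.

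For $i\ge1$ we have $\Pi_i^\perp\theta=\Pi_i^\perp u_i$, so
$$\Xi_i=(b_i^*-b_i)u_i-b_i^*\Pi_iu_i .$$
The gradient of $(\beta,\tau)\mapsto\tau/(\tau+\beta^2)$ is $O(|\beta|)$, so
$$N(\omega_i^*-\omega_i)^2\le C(b_i^2+b_i^{*2})Y_i .$$
Therefore, for $\delta\in\mathcal D_j$,
$$H_j^\delta\le H_J+CN\sum(b_i^*-b_i-\delta_i)^2+C\zeta^2\max_{i<j}Y_i.\tag{6}$$

With $\delta=0$, (4) and (6) give $H_j\le Cr^2+C\zeta^2(s+H_j)$. For small $\zeta$ we conclude that
$$H_j\le Cr^2,\qquad Y_i\le Cr^2\le C\zeta^2N\quad(i\le j).\tag{7}$$
For $J\le i\le j$ we also have $|\gamma_i-\bar\gamma|\le C\zeta^2$. Hence (7) gives
$$\tau_i=\bar\tau+o(1),\qquad\tau_i^*=\bar\tau+o(1),\qquad\|d_i\|^2/N=\bar q+o(1).\tag{8}$$

**Step 4: the response of the mean.** Let $\lambda$ be the direction of a nonzero element of $\mathcal D_j$. This includes each coordinate vector with index in $[J,j)$. By (5), (7) and (8),
$$\|G_\lambda\|\le C\sqrt N,\qquad\Phi_\lambda\le(\sqrt{\bar q}+o(1))\sqrt N .$$

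For $J\le i<j$ and nonzero $\delta\in\mathcal D_j$, the definitions give
$$h_{i+1}-h_i=b_i(z_i-b_i\theta)+b_i^2\theta,$$
$$h_j^\delta-h_j=\|\delta\|\,G_{\delta/\|\delta\|}+\sum\delta_i\big[b_i\theta+(b_i+\delta_i)m_i\big].$$
Since $\|\delta\|\le\zeta$, the last sum has norm at most $C\zeta\sqrt N\|\delta\|$. Likewise $|\gamma_j^\delta-\gamma_j|\le C\zeta\|\delta\|$.

So $(h_j^\delta,\gamma_j^\delta)$ and the points $(h_i,\gamma_i)$, $J\le i\le j$, all lie within $C\zeta$ of $(h_J,\gamma_J)$ in the norm $\|h\|/\sqrt N+|\gamma|$. For any two such points,
$$m[h',\gamma']-m[h,\gamma]=\tilde d\odot(h'-h)+O(\sqrt N|\gamma'-\gamma|),\qquad\tilde d=\int_0^1d[h+x(h'-h),\gamma]\,dx .$$
Here $\|\tilde d-d_J\|^2\le C\zeta^2N\le\zeta N$, so the bound on $\Phi_\lambda$ applies to $\tilde d$. We obtain
$$\|m_j-m_{j-1}\|\le(\sqrt{\bar q}+o(1))\sqrt N\,b_{j-1}\qquad(j>J),\tag{9}$$
$$\|m_j^\delta-m_j\|\le(\sqrt{\bar q}+o(1))\,r\qquad(\delta\in\mathcal D_j).\tag{10}$$

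**Step 5: closing the induction.** Let $j<k$. If $j>J$, then $\sqrt N\beta_j=\|\Pi_{j-1}^\perp(m_j-m_{j-1})\|$. So (8) and (9) give
$$b_j\le(\kappa+o(1))b_{j-1}\le\kappa_1b_{j-1}.$$
Together with $b_J\le\zeta$, this proves the first half of $(A_{j+1})$.

Now let $\delta\in\mathcal D_j$ be obtained by rounding each $b_i^*-b_i$, $J\le i<j$, toward zero to the grid. This random choice is allowed because (5) holds for all grid points at once. By (6) and (7),
$$H_j^\delta\le H_J+Ck+C\zeta^2r^2\le C\zeta r^2 .$$

For $J\le i\le j$ write
$$u_i=(\theta-m_j^\delta)+(m_j^\delta-m_j)+\sum_{l=i}^{j-1}(m_{l+1}-m_l).$$
The $v_i$ are orthonormal, so the triangle inequality gives
$$\Big(\sum_{i=J}^j\xi_i^2\Big)^{1/2}\le\|\Pi_j(\theta-m_j^\delta)\|+\|m_j^\delta-m_j\|+\sum_{l=J}^{j-1}\|\Pi_l(m_{l+1}-m_l)\| .$$
By (5), the first term is at most $C\sqrt\zeta\,r$. By (10), the second is at most $(\sqrt{\bar q}+o(1))r$. By (7), the third is at most $\sum_lb_lY_{l+1}^{1/2}\le C\zeta r$.

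Finally,
$$\sqrt N(b_i^*-b_i)=\frac{a_i\xi_i}{\tau_i^*}+b_i\frac{\sqrt N(\tau_i-\tau_i^*)}{\tau_i^*}.$$
The $\ell_2$ norm of this sequence over $J\le i\le j$ is at most $(\kappa+o(1))r+C\zeta r\le r$. This proves $(A_{j+1})$.

**Step 6: conclusion.** We now have $(A_k)$, and so (7)–(9) hold with $j=k$. By (4), $\Lambda_k\le Cr^2$. Next,
$$\theta^\perp-u_k=\Pi_{k-1}^\perp(m_k-m_{k-1})-\Pi_{k-1}u_k .$$
This has norm at most $Cr$, by (7), (9) and $\sqrt N\kappa_1^{k-1-J}\le1$. The last two claims in (3) follow, for small $\zeta$, from (7), (8) and
$$\|u_k\|^2/N=\tau_k^*-\Delta+\|\Pi_ku_k\|^2/N.\qquad∎$$

## 5. A strong converse for estimation

**Lemma 8.** For every $\eta>0$ there is $c'_\eta>0$ such that the following holds for large $N$ and $t\le T$. If the random vector $\tilde m$ is conditionally independent of $\theta$ given $(S,X,y)$, then
$$\mathbb P\big(\|\theta-\tilde m\|^2\le N(\bar E-\eta)\big)\le e^{-c'_\eta N}.$$

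*Proof.* **Step 1: the mutual information.** Fix $\rho$ and let
$$I_n(t)=I\big(\theta;\,h_0,y_1,\dots,y_n\,\big|\,X,(\theta_i)_{i>\rho N}\big).$$
Let $NE_n(t)$ be the minimum mean squared error for $\theta$ given $(S,X,y_1,\dots,y_n)$. The vector I-MMSE identity [GSV] states that $I_n'=NE_n/2$. Also $I_0=N\rho\,\mathsf i$.

Put
$$A_0=\tfrac12\big[\log(\bar\tau/\Delta)-\bar E/\bar\tau\big],\qquad\mathcal I(t)=\rho\,\mathsf i(\bar\gamma)+\alpha A_0 .$$
By the implicit function theorem, $\bar\gamma$ is $C^1$ in $t$. Differentiating and using $\bar\gamma=t+\alpha/\bar\tau$ gives $\mathcal I'=\bar E/2$. Also $|\mathcal I(t)-\rho\,\mathsf i(t)|\le\alpha/(\Delta t)$. We claim that, uniformly for bounded $t$,
$$I_M(t)=N\mathcal I(t)+o(N).\tag{11}$$

For the upper bound, keep $\bar\tau$ and $A_0$ at their values for $t$. The prediction error of $y_{n+1}$ has second moment $\Delta+E_n$. Gaussians maximize entropy and $\log$ is concave, so for every $u\ge0$,
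$$I_{n+1}(u)-I_n(u)\le\tfrac12\log\Big(1+\frac{E_n(u)}\Delta\Big)\le A_0+\frac{I_n'(u)}{N\bar\tau}.$$

Let $\tilde I_n(u)$ be the average of $I_n$ over $[u,u+N^{-1/2}]$. Then $|\tilde I_n''|\le CN^{3/2}$. Averaging the last display and applying Taylor's theorem gives
$$\tilde I_{n+1}(u)\le\tilde I_n\big(u+1/(N\bar\tau)\big)+A_0+CN^{-1/2}.$$
Iterating $M$ times,
$$I_M(t)\le\tilde I_M(t)\le\tilde I_0\big(t+M/(N\bar\tau)\big)+MA_0+C\sqrt N\le N\mathcal I(t)+C\sqrt N .$$

For the lower bound, fix a large $t_1$. Proposition 7 with $t_{\max}=t_1$ provides the bounded estimator $m_k$. It shows that $E_M(u)\le\bar E(u)+o(1)$ uniformly on $[t,t_1]$. Therefore
$$I_M(t)\ge I_0(t_1)-\frac N2\int_t^{t_1}E_M(u)\,du\ge N\mathcal I(t)-\frac{\alpha N}{\Delta t_1}-o(N).$$
Letting $t_1\to\infty$ proves (11).

**Step 2: concentration of the information density.** Let $z=u\theta+\sqrt u\,g$, where $g$ is a fresh standard Gaussian vector. Put
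$$G=\log\frac{p(z\mid\theta)}{p(z\mid S,X,y)} .$$
By (11) and the continuity of $\bar E$, we can fix a small $u>0$ such that, for large $N$,
$$\mathbb EG=I_M(t+u)-I_M(t)\ge\tfrac12uN(\bar E-\eta/4).$$

We have $G=\log\int e^{\mathcal H_0}-\log\int e^{\mathcal H_u}$, where
$$\mathcal H_u(\vartheta)=-\frac{\|X(\theta-\vartheta)/\sqrt N+\sqrt\Delta w\|^2}{2\Delta}+\langle\sqrt tg^\circ+\sqrt ug,\vartheta-\theta\rangle-\frac{t+u}2\|\vartheta-\theta\|^2 .$$
The coordinates $\vartheta_i$ with $i\le\rho N$ are integrated against $\pi$, and the others equal $\theta_i$.

Consider the convex set on which $\theta\in[-L,L]^N$ and $\|X\|_{\rm op},\|w\|,\|g^\circ\|,\|g\|\le C\sqrt N$. It has probability at least $1-e^{-cN}$. On it, $G$ is $C\sqrt N$-Lipschitz in the Euclidean norm of $(\theta,X,w,g^\circ,g)$. Let $\tilde G$ be a Lipschitz extension. Both $G$ and $\tilde G$ have polynomially bounded second moments, so their means differ by $o(1)$.

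Given $\theta$, Gaussian concentration makes deviations of $\tilde G$ of size $\epsilon N$ exponentially unlikely, for each fixed $\epsilon>0$.

The function $\mathbb E[\tilde G\mid\theta]$ changes by at most $C\sqrt\epsilon N$ when $\epsilon N$ coordinates of $\theta$ change. Consider its sublevel and superlevel sets at a median. By the bounded differences inequality, $\theta$ is within Hamming distance $\epsilon N$ of both sets, outside an exponentially small event. The function has oscillation at most $CN$, so its mean is also within $C\sqrt\epsilon N$ of the median.

Taking $\epsilon$ small, we conclude that outside an exponentially small event,
$$G\ge\tfrac12uN(\bar E-\eta/2).\tag{12}$$

**Step 3.** Let $\tilde p$ be the density of $N(u\tilde m,uI)$. Then
$$G=\log\frac{\tilde p(z)}{p(z\mid S,X,y)}+\sqrt u\,\langle g,\theta-\tilde m\rangle+\frac u2\|\theta-\tilde m\|^2 .$$
Suppose that (12) holds and $\|\theta-\tilde m\|^2\le N(\bar E-\eta)$. Then one of the first two terms is at least $u\eta N/8$.

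The ratio in the first term has mean $1$, by conditional independence. Given $(\theta,\tilde m)$, the second term is a centered Gaussian, with variance at most $CN$ on the event in question. Both possibilities therefore have exponentially small probability. ∎

## 6. Proof of Theorem 3

**Factorizing the likelihood.** Let $Q$ be the product measure under which $S$, $X$ and the seed have their marginal laws and $y$ has Lebesgue measure. Given $(\theta,S)$, the true law of the remaining variables has density $\ell(\theta)$ relative to $Q$. After integrating out $\theta$, the true law has density $Z$.

Let $B=R_kX\Pi_{k-1}^\perp$ be the unqueried block. Under $Q$, successively, $x_j\sim N(0,R_j)$ for $j\ge1$, $z_j\sim N(b_j\Pi_jm_j,I)$, and $B$ is standard Gaussian on its subspace.

The pair $(X,y)$ is determined by $\mathcal F_k$ and $B$. So the chain rule for densities gives
$$\ell(\theta)=\hat\ell(\theta)\,e^{\Lambda_k}\,\mathcal L_\theta(B).\tag{13}$$
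Here $\hat\ell(\theta)$ is the density of the transcript under $\mathbb P^0(\cdot\mid\theta,S)$ relative to $Q$. The factor $\mathcal L_\theta$ is the density of the law in Lemma 4(c), for $j=k-1$, relative to the standard Gaussian.

Multiplying the one-step Gaussian density ratios and comparing with (1) shows that
$$\hat\ell(\vartheta)\,\nu_0(d\vartheta)=\hat Z\,\nu_k(d\vartheta).\tag{14}$$
In particular $\mathbb E[\hat Z/Z]=\int\hat Z\,dQ=1$.

**Truncation.** Let $\theta'$ be a second, conditionally independent sample from the law of $\theta$ given $(S,X,y)$. Primes denote quantities evaluated at $\theta'$ with the same transcript. Write $u=u_k$.

Fix a small constant $\eta$, and let $\eta_1=\min\{\eta,\eta^2/(8L^2)\}$ and $K=K_{\eta_1}$. Take $s\le cN$ with $c$ so small that Proposition 7 applies and $Ks\le\eta^2N$. Let $\mathcal N$ be the event that:

- (3) holds with parameter $\eta_1$ for both $\theta$ and $\theta'$, and
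- $|\langle u,u'\rangle|\le\eta N$.

This event depends only on $(\theta,\theta',\mathcal F_k)$, and not on $B$.

Suppose that (3) holds for $\theta$ and that $|\langle u,u'\rangle|>\eta N$. Then one of the two estimators $\tilde m=m_k\pm\eta u'/(4L^2)$ satisfies
$$\|\theta-\tilde m\|^2\le\|u\|^2-\frac{\eta^2N}{4L^2}\le N(\bar E-\eta_1).$$
Both estimators are conditionally independent of $\theta$ given $(S,X,y)$. By Proposition 7 and Lemma 8, after decreasing $c$, we get $\mathbb P(\mathcal N^c)\le4e^{-2s}$.

**Second moment.** The joint law of the data, the seed and $(\theta,\theta')$ is
$$Z^{-1}\ell(\theta)\ell(\theta')\,\nu_0(d\theta)\,\nu_0(d\theta')\,dQ .$$
For centered Gaussians with covariances $\Sigma,\Sigma'\preceq I$, the product of their density ratios has standard Gaussian mean $\det(\Sigma+\Sigma'-\Sigma\Sigma')^{-1/2}$. With $\psi=\psi_{k-1}$, this gives
$$\mathbb E_Q[\mathcal L_\theta\mathcal L_{\theta'}\mid\mathcal F_k]=(1-\langle\psi,\psi'\rangle^2)^{-(M-k)/2}.$$
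By (13) and (14),
$$\mathbb E\Big[\frac Z{\hat Z}\mathbf 1_{\mathcal N}\Big]\le e^{2Ks}\int\hat Z\,dQ\iint\mathbf 1_{\mathcal N}\,(1-\langle\psi,\psi'\rangle^2)^{-M/2}\,\nu_k(d\theta)\nu_k(d\theta').\tag{15}$$

On $\mathcal N$ we have $\tau_{k-1}^*=\bar\tau+O(\eta)$ for both samples. We also have $\langle\theta^\perp,\theta'^\perp\rangle=\langle u,u'\rangle+O(\sqrt{KsN})$. Hence $|\langle\psi,\psi'\rangle|\le C\eta$, and
$$-\frac M2\log(1-\langle\psi,\psi'\rangle^2)\le(1+C\eta)\frac{\alpha\langle u,u'\rangle^2}{2N\bar\tau^2}+\frac{CKs}\eta .$$

Under $\nu_k^{\otimes2}$, $\langle u,u'\rangle$ is a sum of independent centered variables bounded by $4L^2$. Its variance is $\|d_k\|^2$, which is at most $N(\bar q+\eta)$ for every transcript contributing to (15). By Bernstein's inequality,
$$\nu_k^{\otimes2}\big(|\langle u,u'\rangle|\ge x\big)\le2\exp\Big\{-\frac{x^2}{2N(\bar q+C\eta)}\Big\}\qquad(0\le x\le\eta N).$$

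Since $\alpha\bar q/\bar\tau^2\le\kappa^2<\kappa_1$, we can choose $\eta$ so that
$$(1+C\eta)\,\alpha(\bar q+C\eta)/\bar\tau^2\le\kappa_1<1 .$$
Integrating the tail bound shows that the inner integral in (15) is at most $Ce^{CKs/\eta}$.

Now $\eta$ and $K$ are constants, so $\mathbb E[(Z/\hat Z)\mathbf 1_{\mathcal N}]\le e^{Cs}$. By Markov's inequality,
$$\mathbb P\big(Z>e^{(C+2)s}\hat Z\big)\le5e^{-2s}\le e^{-s}.\qquad∎$$

## 7. Proof of Theorem 1

Put $s=\log(C_1N/\varepsilon^2)$, where $C_1$ is a large constant. We must use at most $e^{Cs}$ operations.

### 7.1 Very small $\varepsilon$ or bounded $N$

Suppose that $s>cN$, or that $N$ is too small for the preceding estimates. Then $N\le Cs$.

Propose $\vartheta\sim\pi^{\otimes N}$ and accept it with probability $\ell(\vartheta)/\varphi_\Delta(0)$. An accepted proposal has law exactly $\mu$, and the acceptance rate is $p(y\mid X)/\varphi_\Delta(0)$.

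With probability at least $1-\varepsilon/2$ we have $\|X\|_{\rm op}^2+\|w\|^2\le Cs$. The acceptance rate is then at least $e^{-Cs}$, so $e^{O(s)}$ proposals give both parts of the theorem.

From now on assume that $N$ is large and $s\le cN$.

### 7.2 A tree of observations

Let $n=(T+1)N$. For $j\le TN$, let $U_j=\theta/N+G_j/\sqrt N$, with independent standard Gaussian vectors $G_j$. Let $U_{TN+1},\dots,U_n$ be $\theta_N,\dots,\theta_1$.

A prefix $U_{\le j}$ is a node at level $j$ of a tree. The root $o$ is the empty prefix, and each leaf determines $\theta$. Every prefix has a sufficient statistic $S$ as in §2, with admissible parameters and $t\le T$.

Let $\pi_j$ be the marginal law of $U_{\le j}$, and let $Z_j=p(y\mid X,U_{\le j})$. Thus $Z_0=p(y\mid X)$. The law of $U_{\le j}$ given $(X,y)$ is
$$\mu_j=(Z_j/Z_0)\,\pi_j .$$

Draw one seed and keep it throughout. For $j<n$, let $\hat Z_j$ be the estimate (1). At the leaves use the exact value $\hat Z_n=Z_n=\ell(\theta)$.

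Let $\lambda$ be the measure on the tree that equals $\hat Z_j\pi_j$ on level $j$, and let $W$ be its total mass. The first part of Theorem 3 gives
$$\mathbb E[W/Z_0]=\sum_{j=0}^n\mathbb E[\hat Z_j/Z_j]=n+1.\tag{16}$$

We also have $\mathbb E[Z_j/Z_{j-1}]\le C$. This follows from the joint convexity of $(p_1,p_2)\mapsto\int p_1^2/p_2$:

- For $j\le TN$, the ratio equals $p(U_j\mid U_{<j},X,y)/p(U_j\mid U_{<j})$. Both densities are mixtures of $N(\vartheta/N,I/N)$ over $\vartheta\in[-L,L]^N$. So the expectation is at most $e^{4L^2}$.
- If $U_j=\theta_i$, then $Z_j$ and $Z_{j-1}$ are Gaussian mixture densities in $y$. Their product mixing measures differ only in coordinate $i$. So the expectation is at most $\mathbb E\exp\{4L^2\|X_{\cdot i}\|^2/(N\Delta)\}\le C$.

Call a leaf *good* if, along its path,
$$Z_j\le A\min(\hat Z_j,\hat Z_{j-1})\qquad\text{for all }1\le j\le n .$$
By Theorem 3 and Markov's inequality, there is a choice $A=e^{Cs}$ for which
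$$\mathbb E\,\mu_n(\text{not good})\le Cne^{-s}.\tag{17}$$

### 7.3 The walk

At each step, propose the parent with probability $1/2$. Otherwise propose a child, drawn from the marginal conditional law of $U_{j+1}$ given $U_{\le j}$. This takes $O(N)$ operations, because $\theta$ has a product law given $U_{\le j}$. Accept with probability $\min(1,\hat Z_{\rm new}/\hat Z_{\rm old})$. If the proposed node does not exist, stay put.

The resulting kernel $\mathsf K$ is reversible for $\lambda$. The flow between levels $j-1$ and $j$ is $\frac12\min(\hat Z_j,\hat Z_{j-1})\pi_j$.

A *trial* starts at $o$ and, before each step, stops with probability $p=e^{-2s}/A$. Let $f(x)$ be the probability that this stopped walk, started at $x$, visits $o$. Then $f(o)=1$, and $f=(1-p)\mathsf Kf$ away from $o$.

The endpoint kernel $\mathsf G=p\sum_{i\ge0}(1-p)^i\mathsf K^i$ is also reversible. By the strong Markov property, $\mathsf G(x,\{o\})=f(x)\mathsf G(o,\{o\})$. Hence the endpoint of a trial has law
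$$f\lambda\Big/\int f\,d\lambda .\tag{18}$$

Put $\chi=\int(1-f)\,d\mu_n$. Conditioned on being a leaf, the endpoint has law $f\mu_n/(1-\chi)$. Since $f\le1$, this law is within total variation distance $\chi$ of $\mu_n$.

To bound $\chi$, compute the Dirichlet form:
$$\begin{aligned}\frac12\sum_{j=1}^n\int\big(f(U_{\le j})-f(U_{<j})\big)^2\min(\hat Z_j,\hat Z_{j-1})\,d\pi_j&=\langle1-f,(I-\mathsf K)(1-f)\rangle_\lambda\\&=\frac p{1-p}\int f(1-f)\,d\lambda\le\frac{pW}2 .\end{aligned}$$
For a good leaf, write $1-f$ as a telescoping sum along its path and apply the Cauchy–Schwarz inequality. This gives
$$\chi\le\mu_n(\text{not good})+\sqrt{nApW/Z_0}.$$
By (16) and (17), $\mathbb E\chi\le Cne^{-s}$.

### 7.4 The output

For large $C_1$, with probability at least $1-\varepsilon/4$ over the data and the seed,
$$\chi\le\varepsilon/4,\qquad W\le e^sZ_0,\qquad Z_0\le A\hat Z_0 .$$
By (18), a trial ends at a leaf, or at the root, with respective probabilities
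$$p_{\rm leaf}=\frac{(1-\chi)Z_0}{\int f\,d\lambda},\qquad p_{\rm root}=\frac{\hat Z_0}{\int f\,d\lambda}.$$
On the event above, both are at least $e^{-s}/(2A)$.

Run $e^{O(s)}$ independent trials. Use enough that, with probability at least $1-\varepsilon/4$, both empirical frequencies $\hat p_{\rm leaf}$ and $\hat p_{\rm root}$ have relative error at most $\varepsilon/4$. Return:

- the vector $\theta$ from the first trial that ends at a leaf;
- the number $\hat Z_0\,\hat p_{\rm leaf}/\hat p_{\rm root}$.

Each step costs $O(N^2\log N)$ operations, and a trial has mean length at most $1/p$. Abort if the total number of steps exceeds $4/\varepsilon$ times the resulting bound on its mean. This happens with probability at most $\varepsilon/4$. On an abort, or if an output is undefined, return arbitrary values. The total cost is at most $e^{O(s)}\le(N/\varepsilon)^C$.

There are four sources of sampling error: bad data or seed, the bias $\chi$, inaccurate frequencies, and the abort. Each contributes at most $\varepsilon/4$. Averaging over the seed cannot increase total variation distance, so part 1 follows.

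Outside the three failure events, the returned number is $(1-\chi)Z_0$ times a ratio of two factors in $[1-\varepsilon/4,1+\varepsilon/4]$. It therefore lies within a factor $1\pm\varepsilon$ of $Z_0$, which is part 2. ∎
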